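\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\g{{\mathfrak g}}
\def\q{{\mathfrak q}}
\def\n{{\mathfrak n}}
\def\m{{\mathfrak m}}
\def\ii{{\mathfrak i}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\def\qed{{\hfill $\Box$}}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf K\"ahler Manifolds of Negative Ricci Curvature
\medskip\\
with Quotients of Finite Volume}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
We show that a complete K\"ahler manifold of pinched negative Ricci curvature with a quotient of finite volume is the product of a bounded symmetric domain and a manifold whose group of holomorphic isometries is discrete. This extends the theorem of Nadel and Frankel to non-compact quotients, and proves Kazhdan's conjecture for all bounded pseudoconvex domains with a quotient of finite K\"ahler--Einstein volume.
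\end{quotation}

\setcounter{section}{-1}

\section{Introduction}

For a connected complex manifold $M$ denote by $\Aut(M)$ its group of biholomorphic transformations and by $\Aut(M)^c$ the identity component of this group. Kazhdan conjectured that an irreducible bounded domain with a compact quotient and a non-discrete automorphism group is symmetric. More generally, let $M$ be the universal cover of a compact manifold with ample canonical bundle. Nadel \cite{N} proved that $\Aut(M)^c$ is semisimple without compact factors. Frankel \cite{F} then showed, by means of harmonic maps, that $M$ is the product of a bounded symmetric domain and a manifold with discrete automorphism group, which settled the conjecture. Another approach for aspherical manifolds was found in \cite{FW}.

Many quotients of interest, such as modular varieties and moduli spaces of curves, have finite volume but are not compact. The question of what happens in this situation goes back to \cite{F}, and the closest results known to us are those of Liu and Wu \cite{LW}. They obtain the semisimplicity of $\Aut(M)^c$ for bounded pseudoconvex domains with a manifold quotient of finite K\"ahler--Einstein volume. They conclude that $M$ is symmetric under further assumptions, which include the contractibility of $M$, the uniform squeezing property, and the irreducibility of the fundamental group of the quotient.

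We prove the full splitting theorem without these assumptions. No bound on the sectional curvature is needed, $M$ need not be simply connected, and the discrete group may have fixed points. For a K\"ahler manifold $M$ let $A(M)$ be the group of its holomorphic isometries.

\begin{theorem}\label{main}\sl Let $(M,g)$ be a connected complete K\"ahler manifold with
\begin{equation}
-a\,g\le\Ric\le-b\,g\label{pinch}
\end{equation}
for some constants $a\ge b>0$. Suppose that $M/\Gamma$ has finite volume for a discrete subgroup $\Gamma\subset A(M)$. Then:
\smallskip

\noindent (i) $M$ is holomorphically isometric to a product $\Omega\times N$, where $\Omega$ is a bounded symmetric domain with a symmetric metric and $A(N)$ is discrete (either factor may be a point);
\smallskip

\noindent (ii) a subgroup of finite index in $\Gamma$ has the form $\Gamma_1\times\Gamma_2$, where $\Gamma_1$ is a lattice in $\Aut(\Omega)^c$ and $\Gamma_2$ has finite index in $A(N)$.
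\end{theorem}

For full automorphism groups we obtain the following.

\begin{theorem}\label{kazhdan}\sl Let $M$ be one of the following manifolds:
\smallskip

\noindent (i) a bounded pseudoconvex domain in $\CC^n$ whose quotient by some discrete subgroup of $\Aut(M)$ has finite K\"ahler--Einstein volume;
\smallskip

\noindent (ii) the universal cover of $X\setminus E$, where $X$ is a connected projective manifold and $E$ is a simple normal crossing divisor with $K_X+E$ ample;
\smallskip

\noindent (iii) an arbitrary bounded domain in $\CC^n$ that is a Galois cover of a quasi-projective manifold or, more generally, of a complete K\"ahler manifold of finite volume with Ricci curvature bounded below.
\smallskip

\noindent Then $M$ is biholomorphic to $\Omega\times N$, where $\Omega$ is a bounded symmetric domain and $\Aut(N)$ is discrete. In particular, if $M$ is not a non-trivial product and $\Aut(M)$ is not discrete, then $M$ is a bounded symmetric domain.
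\end{theorem}

The theorem of Nadel and Frankel is the case $E=\emptyset$ of (ii); it is not used below. By the Schwarz lemma for volume forms, the volume assumption in (i) holds whenever the quotient has finite Kobayashi--Eisenman volume. We make no claim for domains whose quotients are only known to have finite Bergman volume.

Our scheme comes from Isaev's classification \cite{I} of hyperbolic manifolds with automorphism group of dimension $n^2-1$. There one compares the tangent space $V$ of an orbit with $V+iV$, using the compactness of the isotropy subgroup. When all orbits turn out to be complex, with maximal compact isotropy, the fixed point set of an isotropy subgroup is the second factor of a product decomposition (see Propositions 1.1 and 3.1 of \cite{I}). In \cite{I} the isotropy is large because the dimension of the group is prescribed. Our task is to show that finiteness of volume has the same effect.

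The paper is arranged as follows. In Section \ref{sgrowth} we show that holomorphic Killing fields grow at most exponentially (Proposition \ref{growth}). This step replaces compactness and sectional curvature bounds, and it relies on the idea of Kiselman's minimum principle \cite{Ki}. In Section \ref{stensors} we deduce that the $\Gamma$-invariant tensor fields formed from such vector fields vanish (Proposition \ref{vanish}). For compact quotients, the use of vanishing theorems for tensor fields in this problem is due to Nadel \cite{N}.

In Section \ref{sorbits} we apply this to the traces of the adjoint representation, and find that every orbit is complex and has maximal compact isotropy (Proposition \ref{orbits}). Theorem \ref{main} and cases (i), (ii) of Theorem \ref{kazhdan} are obtained in Section \ref{sproduct}, and case (iii) in Section \ref{sdomains}. Section \ref{sexamples} contains examples.

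\section{Growth of Killing Fields}\label{sgrowth}

In Sections \ref{sgrowth}--\ref{sproduct}, unless stated otherwise, $M$ and $\Gamma$ are as in Theorem \ref{main} and $n:=\dim_{\CC}M$. The group $A(M)$ is closed in the isometry group, so it is a Lie group acting properly on $M$. Set $G:=A(M)^c$ and regard its Lie algebra $\g$ as an algebra of complete real vector fields. We fix $o\in M$ and write $r:=d(o,\cdot)$ and $B_R:=\{r\le R\}$. Further, $J$ is the complex structure, $dV$ the volume form and $\Delta$ the Laplace--Beltrami operator. The letter $C$ stands for various positive constants.

\begin{proposition}\label{growth}\sl For every $\xi\in\g$ there is $C$ such that
$$
\int_{B_R}|\xi|^2\,dV\le Ce^{CR}\quad\hbox{for all $R>0$.}
$$
\end{proposition}

We start with a version of the maximum principle.

\begin{lemma}\label{barrier}\sl Let $M$ be any connected complete Riemannian manifold with Ricci curvature bounded below. There is $\kappa>0$ with the following property. Let $A,\lambda\ge0$, and let $\psi:M\to[-\infty,0]$ be continuous. Assume that $\psi$ is smooth and satisfies $\Delta\psi\ge-A$ wherever it is finite, and that $\psi\le A-\lambda$ on $B_1$. Then $\psi\le A-\lambda e^{-\kappa r}$ on $M$.
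\end{lemma}

\noindent{\bf Proof of Lemma \ref{barrier}:} By the Laplacian comparison theorem (see \cite{SY}), there is $C_1>0$ such that $\Delta d(y,\cdot)\le C_1$ wherever $d(y,\cdot)$ is smooth and at least $1/2$. Set $\kappa:=C_1+1$.

Suppose that $\psi+\lambda e^{-\kappa r}$ exceeds $A$ somewhere. Since $\psi\le 0$, this function attains its maximum at some point $x$. We have $r(x)>1$, $\psi(x)>-\infty$ and $\lambda e^{-\kappa r(x)}>A$. Following Calabi, take the point $y$ at distance $1/2$ from $o$ on a minimizing geodesic from $o$ to $x$. The function $\tilde r:=1/2+d(y,\cdot)$ is smooth near $x$, and $\tilde r\ge r$ with equality at $x$. Thus $\psi+\lambda e^{-\kappa\tilde r}$ also has a maximum at $x$. This is impossible, because its Laplacian at $x$ is at least
$-A+\lambda(\kappa^2-\kappa C_1)e^{-\kappa r(x)}>0$.\qed
\medskip

\noindent{\bf Proof of Proposition \ref{growth}:} Let $W$ be the density of $dV$ in local holomorphic coordinates. The K\"ahler metric $g':=-\Ric$ has components $g'_{j\bar k}=\partial_j\partial_{\bar k}\log W$ and K\"ahler form $\omega'=i\partial\bar\partial\log W$. Set
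$$
Y:=J\xi,\qquad \mu=\mu_\xi:=\dv Y.
$$
Write $Y=Z+\overline Z$ with $Z$ holomorphic. Since $\dv\xi=0$, the function $\dv Z=\sum_j(\partial_jZ^j+Z^j\partial_j\log W)$ is real and equals $\mu/2$. Applying $\partial_{\bar k}$, we obtain
\begin{equation}
d\mu_\xi=2g'(J\xi,\cdot),\qquad\hbox{and hence}\quad Y\mu\ge2b|Y|^2.\label{moment}
\end{equation}
We will first show that
\begin{equation}
|\mu|\le Ce^{\kappa r}.\label{mugrowth}
\end{equation}

The field $Y$ may be incomplete. Let $\Phi_s$ be its local flow, and let ${\cal I}_x$ be the maximal interval on which $s\mapsto\Phi_s(x)$ is defined. For $s\in{\cal I}_x$ set
$$
v(x,s):=\int_0^s\mu(\Phi_{s'}(x))\,ds',
$$
so that $\Phi_s^*dV=e^{v(\cdot,s)}dV$. By (\ref{moment}) we have $v_{ss}\ge2b|Y|^2\circ\Phi_s$. The Cauchy--Schwarz inequality therefore bounds the square of the length of the trajectory between times $0$ and $s$ by
$$
\frac{s}{2b}\bigl(v_s(x,s)-v_s(x,0)\bigr).
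$$
As $M$ is complete, this length tends to infinity at a finite endpoint of ${\cal I}_x$. Consequently, $v_s\to+\infty$ at a finite right endpoint and $v_s\to-\infty$ at a finite left endpoint.

The field $\xi=-JY$ is complete, commutes with $Y$ and preserves $dV$. Hence the map
$$
\Psi(x,t):=\exp\bigl(-({\rm Im}\,t)\,\xi\bigr)\bigl(\Phi_{{\rm Re}\,t}(x)\bigr)
$$
is holomorphic on the open set $\{(x,t)\in M\times\CC:{\rm Re}\,t\in{\cal I}_x\}$, and in local coordinates
$$
v(x,{\rm Re}\,t)=\log W(\Psi(x,t))+\log|\det\partial_x\Psi(x,t)|^2-\log W(x).
$$
With $\pi$ denoting the projection to $M$, this gives
\begin{equation}
i\partial\bar\partial\,v(x,{\rm Re}\,t)=\Psi^*\omega'-\pi^*\omega'\ge-\pi^*\omega'.\label{psh}
\end{equation}

Fix $\nu\in\RR$ and consider
$$
Q(x,s):=v(x,s)+\frac{s^2}{2}-\nu s,\qquad \psi_\nu(x):=\min_{s\in{\cal I}_x}Q(x,s).
$$
We have $Q_{ss}\ge1$, and $Q_s(x,\cdot)$ increases from $-\infty$ to $+\infty$ on ${\cal I}_x$, whether or not the endpoints are finite. Thus the minimum is attained at a unique point $\sigma(x)$, and $\sigma$ is smooth by the implicit function theorem. Since $Q(x,0)=0$ and $Q_s(x,0)=\mu(x)-\nu$, we see that
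\begin{equation}
\psi_\nu\le0,\qquad\hbox{and}\quad\psi_\nu(x)=0\quad\hbox{if $\mu(x)=\nu$.}\label{touch}
\end{equation}

Near a given point $x_0$ choose a holomorphic function $t(x)$ such that ${\rm Re}\,t$ and $\sigma$ have the same 1-jet at $x_0$. Because $Q_s(x,\sigma(x))=0$, we have
$$
Q(x,{\rm Re}\,t(x))-\psi_\nu(x)=O(|x-x_0|^4).
$$
The function $({\rm Re}\,t)^2/2-\nu\,{\rm Re}\,t$ is plurisubharmonic, so (\ref{psh}) yields $i\partial\bar\partial\psi_\nu\ge-\omega'$ at $x_0$. Taking the trace and using (\ref{pinch}), we get $\Delta\psi_\nu\ge-2na$ on $M$.

Choose $\delta>0$ and $A\ge2na$ such that $[-\delta,\delta]\subset{\cal I}_x$ and $v(x,\pm\delta)+\delta^2/2\le A$ for all $x\in B_1$. These constants do not depend on $\nu$, and $\psi_\nu\le A-\delta|\nu|$ on $B_1$. By Lemma \ref{barrier},
$$
\psi_\nu(x)\le A-\delta|\nu|e^{-\kappa r(x)}\quad\hbox{for all $x\in M$, $\nu\in\RR$.}
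$$
Setting $\nu=\mu(x)$ and using (\ref{touch}), we arrive at (\ref{mugrowth}).

Finally, let $\eta:=\min\{1,(R+1-r)_+\}$. The integral of $\dv(\eta^2\mu Y)$ vanishes, so (\ref{moment}) implies
$$
2b\int\eta^2|Y|^2\le\int\eta^2(Y\mu+\mu^2)=-2\int\eta\,\mu\,Y\eta.
$$
By the Cauchy--Schwarz inequality, $\int_{B_R}|\xi|^2\le b^{-2}\int_{B_{R+1}}\mu^2$. It remains to apply (\ref{mugrowth}) and Bishop's estimate $\vol B_R\le Ce^{CR}$.\qed

\section{Invariant Tensor Fields}\label{stensors}

The map $\xi\mapsto(\xi-iJ\xi)/2$ extends to a complex-linear homomorphism from $\g_\CC:=\g\otimes\CC$ to the Lie algebra of holomorphic vector fields on $M$. Thus every $T\in\g_\CC^{\otimes m}$ defines a holomorphic section $\widehat T$ of $(T^{1,0}M)^{\otimes m}$. Since $G$ is normal in $A(M)$, the group $\Gamma$ acts on $\g$ by Lie algebra automorphisms, and the map $T\mapsto\widehat T$ is $\Gamma$-equivariant. The goal of this section is the following statement.

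\begin{proposition}\label{vanish}\sl Let $T\in\g_\CC^{\otimes m}$ with $m\ge1$. If the line $\CC T$ is $\Gamma$-invariant, then $\widehat T\equiv0$.
\end{proposition}

We need a Liouville theorem for functions that are invariant up to additive constants. Its proof is a variant of the cut-off argument of \cite{Y}.

\begin{lemma}\label{liouville}\sl Let $M$ be any connected complete Riemannian manifold and $\Gamma$ a discrete group of isometries with $\vol(M/\Gamma)<\infty$. Let $u:M\to[-\infty,\infty)$ be such that $e^u$ is locally Lipschitz and $u$ is subharmonic on the non-empty set $U:=\{u>-\infty\}$. Assume that $u\circ\gamma=u+\tau(\gamma)$ for a homomorphism $\tau:\Gamma\to\RR$, and that
\begin{equation}
\int_{B_R}e^{\alpha u}\,dV\le C_0e^{C_0R}\label{integral}
\end{equation}
for some $\alpha,C_0>0$ and all $R>0$. Then $u$ is harmonic on $U$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{liouville}:} For $\gamma\in\Gamma$ we have
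$$
e^{\alpha\tau(\gamma)}\int_{B_1}e^{\alpha u}=\int_{\gamma B_1}e^{\alpha u}\le C_0e^{C_0(r(\gamma o)+1)}.
$$
Apply this to $\gamma^{\pm k}$, note that $r(\gamma^{\pm k}o)\le k\,r(\gamma o)$, and let $k\to\infty$. It follows that $|\tau(\gamma)|\le L_0\,r(\gamma o)$, where $L_0:=C_0/\alpha$. Set $L:=4L_0$ and
$$
\beta(x):=\inf_{\gamma\in\Gamma}\bigl(\tau(\gamma)+L\,d(x,\gamma o)\bigr).
$$
The $\Gamma$-translates of the set $F:=\{x:r(x)\le d(x,\gamma o)\hbox{ for all }\gamma\in\Gamma\}$ cover $M$. For $x\in F$ we have $r(\gamma o)\le2d(x,\gamma o)$, and therefore $\beta\ge2L_0r$ on $F$. In particular, $\beta$ is finite and $L$-Lipschitz on $M$. Also, $\beta\circ\gamma=\beta+\tau(\gamma)$.

Thus $w:=u-\beta$ is $\Gamma$-invariant, and by (\ref{integral})
$$
\int_{M/\Gamma}e^{\alpha w}\le\int_Fe^{\alpha u-2C_0r}<\infty.
$$
Since $M/\Gamma$ has finite volume, we obtain
\begin{equation}
\int_{M/\Gamma}e^{\varepsilon w}\le\int_{M/\Gamma}(1+e^{\alpha w})=:C_2<\infty\quad\hbox{for $0<\varepsilon\le\alpha$.}\label{uniform}
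\end{equation}

For $R,\theta>0$ let
$$
\eta:=\min\bigl\{1,\,(2-d(\cdot,\Gamma o)/R)_+\bigr\},\qquad\varphi:=\eta^2(e^{\varepsilon w}-\theta)_+.
$$
The function $\varphi$ is Lipschitz and $\Gamma$-invariant, and it has compact support in $U/\Gamma$. The field $\nabla u$ and the non-negative measure $\Delta u$ on $U$ are $\Gamma$-invariant as well. Almost everywhere on $\{e^{\varepsilon w}>\theta\}$ we have
$$
\nabla\varphi=\varepsilon\eta^2e^{\varepsilon w}(\nabla u-\nabla\beta)+2\eta(e^{\varepsilon w}-\theta)\nabla\eta,
$$
whence
$$
-g(\nabla\varphi,\nabla u)\le e^{\varepsilon w}\Bigl(-\varepsilon\eta^2|\nabla u|^2+\bigl(\varepsilon L+\tfrac2R\bigr)\eta|\nabla u|\Bigr)\le\frac{(\varepsilon L+2/R)^2}{4\varepsilon}\,e^{\varepsilon w}.
$$
Outside this set $\nabla\varphi=0$ almost everywhere. We integrate by parts on the orbifold $U/\Gamma$, use (\ref{uniform}), and let $\theta\to0$ and $R\to\infty$. By monotone convergence,
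$$
\int_{U/\Gamma}e^{\varepsilon w}\,\Delta u\le\frac{\varepsilon L^2C_2}{4}.
$$
Letting $\varepsilon\to0$, we conclude from Fatou's lemma that $\Delta u=0$ on $U$.\qed
\medskip

\noindent{\bf Proof of Proposition \ref{vanish}:} Suppose that $\widehat T\not\equiv0$ and set $u:=\log|\widehat T|$. As $\Gamma$ acts on $\CC T$ by a character, $u\circ\gamma=u+\tau(\gamma)$ for a homomorphism $\tau$. For a basis $\{\xi_j\}$ of $\g$ we have $|\widehat T|^{2/m}\le C\sum_j|\xi_j|^2$. Hence Proposition \ref{growth} gives (\ref{integral}) with $\alpha=2/m$.

The mean curvature of the Hermitian bundle $T^{1,0}M$ is the Ricci endomorphism, so that of its $m$th tensor power is at most $-mb$. Bochner's formula (see \cite{Ko}, Chapter III) and the Cauchy--Schwarz inequality then give $\Delta u\ge mb>0$ away from the zeros of $\widehat T$. This contradicts Lemma \ref{liouville}.\qed

\section{Structure of Orbits}\label{sorbits}

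For $p\in M$ let $O(p)$ be its $G$-orbit, $I_p\subset G$ its isotropy subgroup, and $\ii_p$ the Lie algebra of $I_p$. As the action is proper, $O(p)$ is a closed submanifold and $I_p$ is compact. We will also use the principal orbit theorem (see \cite{DK}, Chapter 2). It provides points $p$, called principal, such that every isotropy subgroup contains a conjugate of $I_p$. At a principal point, $I_p$ acts trivially on the normal space to $O(p)$.

\begin{proposition}\label{orbits}\sl Assume that $\g\ne0$. Then the following holds:
\smallskip

\noindent (i) The algebra $\g$ is semisimple.
\smallskip

\noindent (ii) Every orbit is a complex submanifold of $M$.
\smallskip

\noindent (iii) Every $I_p$ is a maximal compact subgroup of $G$. The group $G$ has trivial center and no compact factors, and every orbit is a Hermitian symmetric space of non-compact type.
\end{proposition}

\noindent{\bf Proof:} (i) Suppose that the radical of $\g$ is non-zero. The last non-zero term ${\mathfrak a}$ of its derived series is abelian and is preserved by all automorphisms of $\g$. Choose $p$ for which the space $V:=\{\xi(p):\xi\in{\mathfrak a}\}$ has the largest dimension, and choose $\xi_1,\dots,\xi_k\in{\mathfrak a}$ whose values at $p$ form a basis of $V$.

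Let $\xi\in{\mathfrak a}$ vanish at $p$. Near $p$ we have $\xi=\sum f_j\xi_j$ with $f_j(p)=0$, so the operator $P:=(\nabla\xi)_p$ has image in $V$. Moreover, $P\xi_j(p)=[\xi_j,\xi](p)=0$. Hence $P^2=0$, and since $P$ is skew-symmetric, $P=0$. A Killing field is determined by its 1-jet, so $\xi=0$. Thus $\xi_1,\dots,\xi_k$ is a basis of ${\mathfrak a}$.

For $\xi,\xi'\in{\mathfrak a}$ the flow of $\xi'$ preserves $J\xi$ and $dV$, and therefore preserves $\mu_\xi$. By (\ref{moment}) we get $g'(J\xi,\xi')=0$, so $V\cap JV=0$. It follows that $\widehat T(p)\ne0$ for $T:=\xi_1\wedge\dots\wedge\xi_k$. The line $\CC T$ is $\Gamma$-invariant, which contradicts Proposition \ref{vanish}.
\smallskip

(ii) Let $B$ be the Killing form of $\g_\CC$. For $m\ge1$ let $T_m\in\g_\CC^{\otimes m}$ be the tensor dual, with respect to $B$, to the multilinear form
$$
(\zeta_1,\dots,\zeta_m)\mapsto\tr(\ad\zeta_1\circ\dots\circ\ad\zeta_m).
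$$
Every automorphism of $\g$ fixes $T_m$. Hence $\widehat T_m\equiv0$ by Proposition \ref{vanish}.

Fix $p\in M$. Let $e_p:\g_\CC\to T^{1,0}_pM$ be the evaluation map. Its kernel $\q$ is a subalgebra; let $\n$ be the $B$-orthogonal complement of $\q$. For $\zeta_j\in\n$ we have $B(\zeta_j,\cdot)=\phi_j\circ e_p$ for some covectors $\phi_j$, and thus
$$
\tr(\ad\zeta_1\circ\dots\circ\ad\zeta_m)=(\phi_1\otimes\dots\otimes\phi_m)\bigl(\widehat T_m(p)\bigr)=0.
$$
Therefore, in the associative algebra without unit generated by $\ad\n$, all powers of every element have trace zero, and so every element is nilpotent. In particular, the Lie subalgebra generated by $\n$ consists of ad-nilpotent elements. By Engel's theorem it is nilpotent. It then lies in a Borel subalgebra ${\mathfrak b}$, and in fact in $[{\mathfrak b},{\mathfrak b}]={\mathfrak b}^\perp$, which is the set of ad-nilpotent elements of ${\mathfrak b}$. We conclude that $\q\supset{\mathfrak b}$. Thus $\q$ is parabolic and $\n\subset\q$ is its nilradical.

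We now use the compactness of $I_p$. It implies that the elements of $\ii_p=\g\cap\q$ are ad-semisimple and that $B$ is negative definite on $\ii_p$. The elements of $\g\cap\n\subset\ii_p$ are also ad-nilpotent, so $\g\cap\n=0$. Equivalently, $\n\cap\overline\n=0$, where the bar is conjugation with respect to $\g$. Hence for $V:=T_pO(p)\simeq\g/\ii_p$ we have
$$
\dim_\RR V={\rm codim}_\CC(\q\cap\overline\q)=\dim_\CC(\n+\overline\n)=2\dim_\CC\n.
$$
On the other hand, $V+JV\simeq\g_\CC/\q$ has complex dimension $\dim_\CC\n$. Thus $V=V+JV$, and $O(p)$ is complex.
\smallskip

(iii) We keep the above notation and assume that $p$ is principal. Then $O(p)$ contains no smooth compact complex curve $\Sigma$. Indeed, the normal bundle of $O(p)$ is trivial as a smooth complex vector bundle, and the tangent bundle of $O(p)$ is generated by global holomorphic sections. This would give $\deg(T^{1,0}M|_\Sigma)\ge0$, whereas this degree equals $-\frac1{2\pi}\int_\Sigma\omega'<0$.

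Let $\m:=\g\cap(\n+\overline\n)$, which is the $B$-orthogonal complement of $\ii_p$. We have $\g=\ii_p\oplus\m$ and, by counting dimensions, $\q=(\ii_p)_\CC\oplus\n$. Since $\q/\n$ has the same rank as $\g_\CC$, a maximal abelian subalgebra ${\mathfrak t}\subset\ii_p$ complexifies to a Cartan subalgebra of $\g_\CC$. The roots are imaginary on ${\mathfrak t}$, so the root spaces satisfy $\overline{\g^\alpha}=\g^{-\alpha}$. The space $\n$ is a sum of root spaces, and $\m$ is the $B$-orthogonal sum of the real planes
$$
\m_\alpha:=\g\cap(\g^\alpha+\g^{-\alpha}),\qquad\g^\alpha\subset\n.
$$
On each of these planes $B$ is definite.

Suppose that $B$ is negative definite on some $\m_\alpha$. Then $\m_\alpha+[\m_\alpha,\m_\alpha]$ is isomorphic to ${\mathfrak{su}}_2$ and generates a compact subgroup of $G$. The orbit of $p$ under this subgroup is a compact surface whose tangent plane at $p$ is the complex line $e_p(\g^{-\alpha})$. By homogeneity it is a compact complex curve in $O(p)$, which we have ruled out. Therefore $B$ is positive definite on $\m$.

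As $I_p$ is compact, $\ii_p$ lies in the compact part ${\mathfrak k}$ of a Cartan decomposition of $\g$. Both $\dim\ii_p$ and $\dim{\mathfrak k}$ equal the negative index of $B$, so $\ii_p={\mathfrak k}$. Let $K:=I_p^c$. By the structure theory of semisimple groups (see \cite{H}, Chapter VI), $K$ contains the center and the compact factors of $G$, and every compact subgroup of $G$ lies in a conjugate of $K$. Since $p$ is principal, every isotropy subgroup also contains a conjugate of $K$, and hence is conjugate to $K$.

It follows that the center and the compact factors of $G$ act trivially on $M$, so they are trivial. Each orbit is thus the symmetric space $G/K$ of non-compact type with an invariant Hermitian structure, and is therefore Hermitian symmetric (see \cite{H}, Chapter VIII).\qed

\section{The Product Decomposition}\label{sproduct}

We now put the orbits together, following the proof of Proposition 3.1 of \cite{I}. Fix an isotropy subgroup $K\subset G$ and let $N$ be its fixed point set. By Bochner's linearization theorem, $N$ is a closed complex submanifold, and $T_xN$ is the space of $K$-fixed vectors in $T_xM$.

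\begin{proposition}\label{product}\sl For a suitable invariant K\"ahler structure on $\Omega:=G/K$, the map
$$
\Theta:\Omega\times N\to M,\qquad(hK,x)\mapsto hx,
$$
is a holomorphic isometry onto $M$. The group $A(N)$ is discrete.
\end{proposition}

\noindent{\bf Proof:} There is nothing to prove if $\g=0$, so we may apply Proposition \ref{orbits}. Every orbit is a copy of $G/K$, on which $K$ has exactly one fixed point. Hence $N$ meets every orbit once, and $\Theta$ is bijective.

All points of $M$ are principal. For $x\in N$ the group $K$ therefore acts trivially on the orthogonal complement of $T_xO(x)$, while it fixes no non-zero vector of $T_xO(x)$. Thus $T_xM=T_xO(x)\oplus T_xN$ is an orthogonal sum of complex subspaces. By equivariance, $\Theta$ is a diffeomorphism. In particular, $N$ is connected.

The pull-back of the K\"ahler form of $M$ has the form $\omega_x+\omega_N$. Here $\omega_N$ is the K\"ahler form of $N$, and $\omega_x$ is an invariant 2-form on $G/K$ depending on $x\in N$. Since the pull-back is closed, $\omega_x$ is in fact independent of $x$.

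The $K$-module $\g/{\mathfrak k}$ is a sum of pairwise inequivalent irreducible modules, one for each simple ideal of $\g$. These are mutually orthogonal for any invariant metric, and on each of them such a metric is a positive multiple of the Killing form. For the metric induced from $O(x)$, the multiples are determined by $\omega_x$ and the condition $J^2=-1$. Consequently, neither the metric nor the complex structure on $G/K$ depends on $x$, and $\Theta$ is a holomorphic isometry.

Finally, if $f\in A(N)^c$, then ${\rm id}\times f$ lies in $G$. It therefore preserves every orbit $\Omega\times\{x\}$, so $f={\rm id}$.\qed
\medskip

\noindent{\bf Proof of Theorem \ref{main}:} By Harish-Chandra's theorem $\Omega$ is a bounded symmetric domain, and $G=\Aut(\Omega)^c$ (see \cite{H}, Chapter VIII). This gives (i).

Every element of $A(M)$ normalizes $G$. It permutes the orbits $\Omega\times\{x\}$, and also the fixed point sets $\{z\}\times N$ of the maximal compact subgroups of $G$. Hence $A(M)=A(\Omega)\times A(N)$. Since $G$ has finite index in $A(\Omega)$, we may assume that $\Gamma\subset G\times A(N)$. Set $\Gamma_1:=\Gamma\cap G$ and $\Gamma_2:=\Gamma\cap A(N)$.

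Choose a non-empty open set $U\subset N$ whose translates under $A(N)$ are pairwise disjoint. Then $(\Omega/\Gamma_1)\times U$ embeds in $M/\Gamma$, so $\Gamma_1$ is a lattice in $G$. By Borel's density theorem its normalizer in $G$ is discrete (see \cite{R}, Chapter V), and hence contains $\Gamma_1$ with finite index. The projection of $\Gamma$ to $G$ lies in this normalizer. Thus the elements of $\Gamma$ that project into $\Gamma_1$ form a subgroup of finite index, and this subgroup is $\Gamma_1\times\Gamma_2$. Lastly,
$$
[A(N):\Gamma_2]\cdot\vol U\le\vol(N/\Gamma_2)<\infty,
$$
which proves (ii).\qed
\medskip

\noindent{\bf Proof of Theorem \ref{kazhdan} in cases (i), (ii):} Every bounded pseudoconvex domain carries a complete K\"ahler metric with $\Ric=-g$ (see \cite{CY}, \cite{MY}). In case (ii), $X\setminus E$ carries such a metric of finite volume (see \cite{KoR}). Thus Theorem \ref{main} applies in both cases, and $N$ is again complete with $\Ric=-g$. A complex manifold has at most one complete metric of this kind (see \cite{CY}, \cite{MY}), so $\Aut(N)=A(N)$ is discrete.\qed

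\section{The Case of Arbitrary Bounded Domains}\label{sdomains}

It remains to treat case (iii) of Theorem \ref{kazhdan}. Every quasi-projective manifold has a K\"ahler metric of Poincar\'e type, which is complete and has finite volume and bounded curvature (see \cite{A}). We therefore assume that $M$ is a bounded domain, $\Gamma$ is the group of the covering, and $g$ is a $\Gamma$-invariant complete K\"ahler metric with Ricci curvature bounded below and $\vol(M/\Gamma)<\infty$. The symbols $r$, $B_R$, $\Delta$ refer to $g$.

By H. Cartan's theorem, $\Aut(M)$ is a Lie group acting properly on $M$. In this section $\g$ is the Lie algebra of $G:=\Aut(M)^c$. Since $G$ need not preserve $g$, we measure tensors by means of bounded holomorphic functions.

\begin{proposition}\label{vanish2}\sl The conclusion of Proposition \ref{vanish} holds in this setting.
\end{proposition}

\noindent{\bf Proof:} Let ${\cal F}$ be the set of holomorphic functions on $M$ of modulus less than 1. We first show that for every $\xi\in\g$ there is $C$ such that
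\begin{equation}
|\xi f|\le Ce^{\kappa r}\quad\hbox{for all $f\in{\cal F}$.}\label{cara}
\end{equation}
Set $F(x,t):=f(\exp(t\xi)x)$ for $t\in\RR$. The flow of $J\xi$ is defined on $B_1$ for times $|s|<2\delta$, for some $\delta>0$, and the flow of $\xi$ is defined for all times. Hence for $x\in B_1$ the function $F(x,\cdot)$ extends holomorphically to the strip $|{\rm Im}\,t|<2\delta$, with $|F|<1$.

Let $k$ be a function on $\RR$ whose Fourier transform is smooth, is supported in $[-2,2]$ and equals 1 on $[-1,1]$, so that $\int k=1$. By dominated convergence,
$$
\xi f(x)=-\lim_{j\to\infty}\int_\RR F(x,t)\,4^jk'(2^jt)\,dt=-\int_\RR F(x,t)k'(t)\,dt-\sum_{j=0}^\infty f_j(x),
$$
where
$$
f_j(x):=\int_\RR F(x,t)\,4^j\ell(2^jt)\,dt,\qquad\ell(t):=4k'(2t)-k'(t).
$$
The functions $f_j$ are holomorphic on $M$.

We can write $\ell=\ell_++\ell_-$, where $\ell_\pm(t)=\int e^{ity}\chi_\pm(y)\,dy$ with $\chi_\pm$ smooth and supported in $\pm[1,4]$. Two integrations by parts give $|\ell_\pm(t\pm is)|\le Ce^{-s/2}/(1+t^2)$ for $s\ge0$. For $x\in B_1$ we shift the line of integration in the two corresponding parts of $f_j(x)$ by $\pm i\delta$. This yields a constant $C_3$, independent of $f$ and $j$, such that
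$$
|f_j|\le C_32^j\ \hbox{ on $M$},\qquad|f_j|\le C_32^je^{-\delta2^{j-1}}\ \hbox{ on $B_1$}.
$$
Lemma \ref{barrier}, applied with $A=0$ to $\log(|f_j|/(C_32^j))$, now gives
$$
|f_j|\le C_32^j\exp\bigl(-\delta2^{j-1}e^{-\kappa r}\bigr).
$$
Since $\sum_{j\ge0}2^je^{-c2^j}\le2/c$ for $c>0$, estimate (\ref{cara}) follows.

Suppose now that $\CC T$ is $\Gamma$-invariant and $\widehat T\not\equiv0$. Define
$$
u:=\log\sup\bigl\{|\widehat T(dh_1,\dots,dh_m)|:h_1,\dots,h_m\in{\cal F}\bigr\}.
$$
By the Cauchy estimates $e^u$ is locally Lipschitz, so $u$ is plurisubharmonic. As $M$ is bounded, $u$ is finite exactly on the connected set $U:=\{\widehat T\ne0\}$. The family ${\cal F}$ is $\Gamma$-invariant, so $u\circ\gamma=u+\tau(\gamma)$ for a homomorphism $\tau$. Condition (\ref{integral}) follows from (\ref{cara}) and Bishop's estimate. Thus $u$ is harmonic on $U$ by Lemma \ref{liouville}.

By Montel's theorem, the supremum at a fixed point $x_0\in U$ is attained for some $h_1,\dots,h_m\in{\cal F}$. The function $\log|\widehat T(dh_1,\dots,dh_m)|-u$ is subharmonic and non-positive on $U$ and vanishes at $x_0$, so it vanishes identically. For any $x\in U$, compose $h_1$ with an automorphism of the unit disc that takes $h_1(x)$ to 0. By the definition of $u$ we get
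$$
e^{u(x)}\ge\frac{e^{u(x)}}{1-|h_1(x)|^2}.
$$
Hence $h_1\equiv0$, which contradicts $u(x_0)>-\infty$.\qed
\medskip

\noindent{\bf Proof of Theorem \ref{kazhdan} in case (iii):} Equip $M$ with its Bergman metric, for which $A(M)=\Aut(M)$. Apart from the properness of the action and the presence of an invariant K\"ahler metric, the proofs of Propositions \ref{orbits} and \ref{product} use only three facts.

The first is Proposition \ref{vanish}, which we replace by Proposition \ref{vanish2}. The second is the identity $d\mu_\xi=2g'(J\xi,\cdot)$ with $g'$ positive definite. It holds, with the same proof, if divergences are taken with respect to the invariant volume form whose density $W$ is the Bergman kernel on the diagonal; then $g'$ is the Bergman metric. The third is the absence of compact complex curves in the orbits, which is obvious in a domain of $\CC^n$.

Thus $M$ is biholomorphic to $\Omega\times N$. The group $\Aut(N)$ is a closed subgroup of $\Aut(M)$ that meets $G$ trivially, so it is discrete.\qed

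\section{Examples}\label{sexamples}

We conclude with examples that explain the form of the theorems.

The factor $N$ does occur for non-compact quotients. The Teichm\"uller space of closed surfaces of genus at least 2 is a bounded pseudoconvex domain and a Galois cover of a quasi-projective manifold. Its automorphism group is discrete by Royden's theorem \cite{Ro}.

The finiteness of volume cannot be dropped. For $n\ge2$ and $\alpha>0$, $\alpha\ne2$, the domain
$$
E_\alpha:=\bigl\{(z',z_n)\in\CC^{n-1}\times\CC:|z'|^2+|z_n|^\alpha<1\bigr\}
$$
is bounded and pseudoconvex, so it has a complete metric satisfying (\ref{pinch}). Its automorphism group has real hypersurface orbits (cf. \cite{I}), which is impossible for a product as in Theorem \ref{kazhdan}. Nor is it enough to assume that $M/\Aut(M)$ is compact, as the non-symmetric bounded homogeneous domains of \cite{P-S} show.

Finally, one cannot take $b=0$ in (\ref{pinch}), even if the scalar curvature is a negative constant. On $\{(z,w)\in\CC^2:{\rm Im}\,z>0\}$ consider the K\"ahler metric with potential
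$$
-\log{\rm Im}\,z+\frac{({\rm Im}\,w)^2}{{\rm Im}\,z}.
$$
It is invariant under the standard transitive action of $SL_2(\RR)\ltimes\RR^2$, hence complete, and the quotient by $SL_2(\ZZ)\ltimes\ZZ^2$ has finite volume. The volume density is a constant multiple of $({\rm Im}\,z)^{-3}$, so the Ricci form is negative semi-definite of rank one. This manifold is homogeneous and contains complex lines, so it admits no decomposition as in Theorem \ref{main}.

\end{document}
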